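\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}

\title{Admissible shrinkage confidence sets for a normal mean from superharmonic priors: Resolving Faith's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dimension $p\ge3$, the usual confidence sphere for a normal mean is inadmissible. In 1976, Faith proposed replacing it by a region derived from a multivariate $t$-type prior, but its dominance was established only for $p=3$ and $p=5$. We prove dominance in every dimension $p\ge3$. We view the region as the inversion of a penalized likelihood ratio test, which turns coverage into a question of stochastic dominance. We then show that the test statistic is dominated by $\chi^2_p$ for \emph{every} superharmonic prior. This is a counterpart for confidence sets of Stein's minimaxity theorem for point estimators. For an explicit range of hyperparameters, we show that Faith's region also has smaller volume at every observation, and we prove that it is admissible when the prior has harmonic tails. At every confidence level above $1-1/e$, this yields a closed-form, convex, admissible confidence set that strictly improves on the usual sphere in both coverage and volume. In high dimensions, Stein's harmonic prior itself gives an admissible improvement.
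\end{abstract}

\section{Introduction}\label{sec:intro}

Shrinkage is a routine part of point estimation in several dimensions, and its theory is well developed. In particular, a generalized Bayes estimator of a normal mean is minimax whenever its prior is superharmonic \cite{stein81}, and suitable priors of this kind give admissible estimators \cite{brown71}. The theory of the corresponding confidence sets is much less complete. Sets built from shrinkage priors are easy to write down, but their frequentist coverage has mostly been checked by simulation or by asymptotic expansion.

Formally, we observe $X\sim\mathcal N(\theta,I_p)$ with $p\ge3$ and unknown $\theta\in\RR^p$. Given $\alpha\in(0,1)$, let $t=c^2$ be the $1-\alpha$ quantile of $\chi^2_p$. The usual confidence set is
\[
\cC_0(x)=\{\theta:\|\theta-x\|^2\le t\}.
\]
It has coverage $1-\alpha$ and volume $V_0=\omega_pt^{p/2}$, where $\omega_p$ is the volume of the unit ball. We say that $\cC$ \emph{strictly dominates} $\cC_0$ if
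\begin{equation}\label{eq:dom}
\PP_\theta\big(\theta\in\cC(X)\big)>1-\alpha\ \text{ for all }\theta,
\qquad
\vol\cC(x)<V_0\ \text{ for all }x.
\end{equation}
The set $\cC_0$ is admissible for $p\le2$ \cite{joshi69} and inadmissible for $p\ge3$ \cite{brown66,joshi67}, as anticipated by Stein \cite{stein62}. One would like an explicit replacement that satisfies \eqref{eq:dom} and cannot itself be improved.

\subsection{Faith's problem}

An early candidate is due to Faith \cite{faith76}. It is based on the prior density
\[
\pi_{a,b}(\theta)=(b+\|\theta\|^2)^{-a/2},\qquad a>0,\ b\ge0,
\]
and, up to a renaming of the hyperparameters, it is
\begin{equation}\label{eq:faith}
\cC_{a,b}(x)=\Big\{\theta:\ \|\theta-x\|^2+a\log\frac{b+\|\theta\|^2}{b+\|x\|^2}\le t\Big\}.
\end{equation}
This is a region of highest posterior density, and it is convex when $b\ge a/8$. The choice $(a,b)=(p-2,0)$ is Stein's harmonic prior. When $b=0$, we set $\cC_{a,0}(0)=\{0\}$ and include the origin in every $\cC_{a,0}(x)$.

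Our account of Faith's report follows the survey \cite{ch12}. According to it, smaller volume and higher coverage were established for some ranges of the hyperparameters when $p=3$ or $p=5$, and little else was proved. We call the question of dominance in general dimension \emph{Faith's problem}. To our knowledge it has remained open. We also know of no earlier proof that an explicit set dominating $\cC_0$ is admissible.

\subsection{Summary and outline}

Our approach takes its organizing idea from Batlle, Patil, Stanley, Owhadi and Kuusela \cite{batlle}. They recognize a geometrically defined interval for constrained inverse problems as an inverted likelihood ratio test. Its coverage at all levels is then equivalent to the stochastic dominance of one statistic by a chi-squared law. They use this equivalence to refute the Burrus conjecture. We make the same reduction with a log-prior penalty in place of the constraint, and here the dominance turns out to hold. Our contributions are as follows.

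\begin{itemize}
\item[(1)] \textbf{Coverage from superharmonicity.} In Section~\ref{sec:inversion}, Theorem~\ref{thm:sd} shows that the penalized statistic is stochastically dominated by $\chi^2_p$ for every superharmonic prior. The prior need not be symmetric, and there is no restriction on the level.

\item[(2)] \textbf{Volume reduction.} In Section~\ref{sec:volume}, Theorem~\ref{thm:vol} gives an explicit condition under which $\cC_{a,b}(x)$ is smaller than $\cC_0(x)$ for all $x$. The condition on $a$ is sharp, apart from one boundary value. Proposition~\ref{prop:high} removes the condition on $b$ in high dimensions.

\item[(3)] \textbf{Resolving Faith's problem.} In Section~\ref{sec:faith}, Theorem~\ref{thm:main} combines these results with a proof that $\cC_{p-2,b}$ is admissible.
\end{itemize}

\subsection{Other related work}

\paragraph{Recentered spheres.}
Hwang and Casella \cite{hc82} proved that recentering $\cC_0$ at a positive-part James--Stein estimator increases coverage, for a range of shrinkage constants. The volume is unchanged.

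\paragraph{Sets of reduced volume.}
Shinozaki \cite{shinozaki} and Tseng and Brown \cite{tb97} construct smaller sets whose coverage is exactly $1-\alpha$. Berger \cite{berger80} and Casella and Hwang \cite{ch83} derive ellipsoids and spheres from Bayes and empirical Bayes arguments. Samworth \cite{samworth} and Efron \cite{efron} give further constructions. For these last four proposals, coverage over the whole parameter space is supported by expansions and numerical work.

\paragraph{Superharmonic priors and admissibility.}
The role of superharmonicity in quadratic risk is due to Stein \cite{stein81}. Our admissibility proof uses the method of Blyth \cite{blyth}, with cutoffs of vanishing energy as in Brown \cite{brown71}.

\section{Shrinkage confidence sets from test inversion}\label{sec:inversion}

\subsection{Formulation and inversion of penalized likelihood ratio tests}

Let $\pi,m:\RR^p\to(0,\infty]$ be finite almost everywhere. To test a hypothesized value $\theta$, we use the statistic
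\begin{equation}\label{eq:stat}
\lambda(\theta,x)=\|x-\theta\|^2-2\log\pi(\theta)+2\log m(x),
\end{equation}
with $\lambda=-\infty$ where $\pi(\theta)=\infty$. Inverting the test gives the set $\cC(x)=\{\theta:\lambda(\theta,x)\le t\}$. Constant $\pi=m$ gives $\cC_0$, and $\pi=m=\pi_{a,b}$ gives $\cC_{a,b}$.

The coverage of $\cC$ at $\theta$ is $\PP_\theta(\lambda(\theta,X)\le t)$. Hence, as in \cite{batlle}, the set is valid at every level if and only if
\begin{equation}\label{eq:sd}
\PP_\theta\big(\lambda(\theta,X)>t\big)\le\PP(\chi^2_p>t)\qquad\text{for all }t>0\text{ and all }\theta.
\end{equation}

\subsection{Stochastic dominance for superharmonic priors}

We use two standard facts about a superharmonic function $u$ on $\RR^p$ \cite[Chapter 3]{ag}. First, $\min(u,\kappa)$ is superharmonic for each constant $\kappa$. Second, the mean of $u$ over the sphere of radius $r$ about a point is nonincreasing in $r$, and is at most the value of $u$ at that point.

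\begin{theorem}[Chi-squared dominance]\label{thm:sd}
If $m$ is superharmonic and $m\le\pi$, then \eqref{eq:sd} holds. For given $t$ and $\theta$, the inequality is strict if $m(x)<\pi(\theta)$ on a subset of positive surface measure of the sphere $\|x-\theta\|^2=t$.
\end{theorem}

\begin{proof}[Proof sketch]
The test rejects when $m(x)/\pi(\theta)$ exceeds a decreasing function of $\|x-\theta\|$. Truncate the ratio at this function and average over spheres about $\theta$. The average decreases with the radius, at a rate that bounds the rejection probability on each sphere. An integration by parts then shows that a constant $m$ is least favorable. See Appendix~\ref{app:sd} for details.
\end{proof}

\subsection{Illustrative examples}

\begin{example}[Faith's region]\label{ex:faith}
We have
\[
\Delta\pi_{a,b}(\theta)=-a\,\frac{pb+(p-2-a)\|\theta\|^2}{(b+\|\theta\|^2)^{a/2+2}},
\]
so $\pi_{a,b}$ is superharmonic for $0<a\le p-2$ and $b>0$. Letting $b\downarrow0$ gives the same for $b=0$. Moreover, $\pi_{a,b}(x)<\pi_{a,b}(\theta)$ whenever $\|x\|>\|\theta\|$, which holds on an open part of every sphere about $\theta$. Thus $\cC_{a,b}$ has coverage strictly greater than $1-\alpha$ at every $\theta$.
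\end{example}

\begin{example}[Bayes sets]\label{ex:bayes}
Let $\phi$ be the $\mathcal N(0,I_p)$ density, and let $k$ be its value on the sphere of radius $c$. Under the loss $k\vol(\cC)-\mathbf 1\{\theta\in\cC\}$ of \cite{joshi69}, the generalized Bayes set for a prior $\pi$ consists of the points whose posterior density is at least $k$. It is the inversion of \eqref{eq:stat} with $m=\phi*\pi$. If $\pi$ is superharmonic, then so is $m$, and $m\le\pi$. Hence the Bayes set of every superharmonic prior has frequentist coverage at least $1-\alpha$.
\end{example}

\section{The volume of the inverted set}\label{sec:volume}

We now specialize to $\cC_{a,b}$. The comparison of volumes is governed by the number
\begin{equation}\label{eq:gamma}
\gamma=\frac p2\Big(1-\frac at\Big).
\end{equation}
Note that $\gamma>1$ if and only if $t>ap/(p-2)$. For $a=p-2$, this reads $t>p$.

\begin{theorem}[Uniform volume reduction]\label{thm:vol}
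Let $a>0$.
\begin{itemize}
\item[(i)] If $\gamma>1$ and $b\ge16\,t\,\gamma^2/(\gamma-1)^2$, then $\vol\cC_{a,b}(x)<V_0$ for every $x$.
\item[(ii)] If $\gamma<1$, then for every $b\ge0$ we have $\vol\cC_{a,b}(x)>V_0$ for all sufficiently large $\|x\|$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof sketch]
The slices of $\cC_{a,b}(x)$ orthogonal to $x$ are balls. We bound their largest squared radius and the curvature of the squared radius along the axis. This places the set inside an ellipsoid. For large $\|x\|$, the first bound reduces the log-volume by about $\gamma a/\|x\|^2$, and the second increases it by about $a/\|x\|^2$. See Appendix~\ref{app:vol}.
\end{proof}

For $a=p-2$ at the $95\%$ level, the condition in (i) holds once $b/t$ is at least $289$, $79$, $39$ and $20$ for $p=3$, $5$, $10$ and $100$, respectively. Such priors are diffuse, so the guaranteed gain in low dimensions is small. In high dimensions, no condition on $b$ is needed and the gain is large.

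\begin{proposition}[All scales in high dimensions]\label{prop:high}
Let $a=p-2$ and $p+102\le t\le2p$.
\begin{itemize}
\item[(i)] For each $K>0$ there is $\beta_K>0$, depending only on $K$, such that
\[
\vol\cC_{a,b}(x)\le2(1+\sqrt K)\sqrt p\;e^{-\beta_K(p-1)}\,V_0\qquad\text{whenever }b+\|x\|^2\le Kt.
\]
\item[(ii)] There is an absolute constant $p_0$ such that, for $p\ge p_0$, we have $\vol\cC_{a,b}(x)<V_0$ for all $b\ge0$ and all $x$.
\end{itemize}
\end{proposition}

\begin{proof}
See Appendix~\ref{app:high}.
\end{proof}

\section{Resolving Faith's problem}\label{sec:faith}

A possibly randomized confidence procedure is a measurable function $\psi(x,\theta)\in[0,1]$, which gives the probability of including $\theta$ when $x$ is observed. Adding a fixed point to every confidence set changes no volume, so admissibility must be understood up to null sets \cite{joshi69}. We call $\cC$ \emph{admissible} if the conditions
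\begin{equation}\label{eq:adm}
\int\psi(x,\theta)\,d\theta\le\vol\cC(x)\ \text{ for a.e.\ }x,
\qquad
\EE_\theta\,\psi(X,\theta)\ge\PP_\theta(\theta\in\cC(X))\ \text{ for a.e.\ }\theta
\end{equation}
imply that $\psi(x,\theta)=\mathbf 1\{\theta\in\cC(x)\}$ for almost every $(x,\theta)$.

\begin{theorem}[Dominance and admissibility of Faith's region]\label{thm:main}
Let $p\ge3$.
\begin{itemize}
\item[(i)] For every $\alpha\in(0,1)$, the set $\cC_{a,b}$ strictly dominates $\cC_0$ provided that
\[
0<a\le p-2,\qquad a<\frac{(p-2)\,t}{p},\qquad b\ge\frac{16\,t\,\gamma^2}{(\gamma-1)^2}.
\]
\item[(ii)] If $1-\alpha>1-1/e$, then $a=p-2$ is allowed in (i). The resulting set is convex, admissible, and strictly dominates $\cC_0$.
\item[(iii)] Fix $\alpha<1/2$. For all sufficiently large $p$ and all $b\ge0$, the set $\cC_{p-2,b}$ is admissible and strictly dominates $\cC_0$. This includes Stein's harmonic prior.
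\end{itemize}
\end{theorem}

The remaining ingredient is the following lemma.

\begin{lemma}[Admissibility for harmonic tails]\label{lem:adm}
For every $p\ge3$, $b\ge0$ and $t>0$, the set $\cC_{p-2,b}$ is admissible.
\end{lemma}

\begin{proof}[Proof sketch]
We multiply the prior by a slowly varying weight that makes it integrable. This moves the boundary of the optimal set by an amount proportional to the logarithmic gradient of the weight. The resulting regret is quadratic in that gradient. It can be made to vanish because $\|\theta\|^{2-p}d\theta$ has the radial growth of planar Lebesgue measure. See Appendix~\ref{app:adm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Example~\ref{ex:faith} and Theorem~\ref{thm:vol}(i).

For (ii), recall that a log-concave random variable exceeds its mean with probability at least $1/e$ \cite{grunbaum}. Applied to $\chi^2_p$, this gives $t>p$, so $a=p-2$ is allowed. The Hessian of $a\log(b+\|\theta\|^2)$ is at least $-\frac a{4b}I_p$, and $b\ge16t>a$, so the set is convex. Admissibility is Lemma~\ref{lem:adm}.

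For (iii), the central limit theorem gives $p+102\le t\le2p$ for large $p$. Now apply Example~\ref{ex:faith}, Proposition~\ref{prop:high}(ii) and Lemma~\ref{lem:adm}.
\end{proof}

\begin{remark}[Role of the dimension]
For $p\le2$, every positive superharmonic function on $\RR^p$ is constant. The construction therefore offers an improvement in exactly the dimensions in which $\cC_0$ is inadmissible.
\end{remark}

\section{Discussion}

Treating Faith's region as an inverted test separates its coverage from its volume. Coverage follows from superharmonicity alone, while the volume depends on the shape of the prior. Several questions are not settled here.

\begin{itemize}
\item \textbf{Small scales in low dimensions.} Coverage and admissibility of $\cC_{p-2,b}$ hold for every $b\ge0$. The volume inequality is proved only for large $b$ or large $p$, and we have not optimized the constants. The boundary case $\gamma=1$ is also left open.
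\item \textbf{Expected volume.} Our notion of admissibility compares volumes at each observation. We do not claim admissibility against competitors that are smaller only in expectation. The Bayes sets of Example~\ref{ex:bayes} are natural candidates for that stronger property.
\item \textbf{Spherical sets and unknown variance.} Theorem~\ref{thm:sd} does not cover the empirical Bayes spheres of \cite{ch83}, and we have assumed that the variance is known.
\end{itemize}

\appendix

\section{Proofs in Section~\ref{sec:inversion}}\label{app:sd}

\subsection{Proof of Theorem~\ref{thm:sd}}

Fix $t=c^2>0$ and $\theta$. If $\pi(\theta)=\infty$, the test never rejects and there is nothing to prove. Otherwise, put
\[
u(\xi)=\frac{m(\theta+\xi)}{\pi(\theta)},\qquad h(r)=e^{(t-r^2)/2}.
\]
The function $u$ is superharmonic with $u(0)\le1$, and $\lambda(\theta,\theta+\xi)>t$ if and only if $u(\xi)>h(\|\xi\|)$. Let $\Omega$ be uniform on the unit sphere, and define
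\[
q(r)=\PP\big(u(r\Omega)>h(r)\big),\qquad W(r,\kappa)=\EE\min\big(u(r\Omega),\kappa\big),\qquad G(r)=W(r,h(r)).
\]
In polar coordinates,
\begin{equation}\label{eq:polar}
\PP_\theta(\lambda(\theta,X)>t)=A\int_0^\infty r^{p-1}h(r)q(r)\,dr,
\end{equation}
where $A>0$ depends only on $p$ and $t$.

Since $\min(u,\kappa)$ is superharmonic, $W(r,\kappa)$ is nonincreasing in $r$ and is at most $\min(1,\kappa)$. For $\kappa>\kappa'$, we also have
\[
\min(u,\kappa)-\min(u,\kappa')\ge(\kappa-\kappa')\mathbf 1\{u>\kappa\}.
\]
Hence, for $r<r'$,
\[
G(r')\le W(r,h(r'))\le G(r)-\big(h(r)-h(r')\big)q(r).
\]
So $G$ is nonincreasing, and $-G'(r)\ge rh(r)q(r)$ wherever $G$ is differentiable. A nonincreasing function is differentiable almost everywhere, and its decrease is at least the integral of $-G'$. As $G\ge0$, it follows that
\begin{equation}\label{eq:key}
\int_r^\infty s\,h(s)q(s)\,ds\le G(r)\le\min(1,h(r))\qquad\text{for all }r>0.
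\end{equation}
Multiply by $(p-2)r^{p-3}$ and integrate over $r$. By Tonelli's theorem,
\begin{equation}\label{eq:hardy}
\int_0^\infty s^{p-1}h(s)q(s)\,ds\le(p-2)\int_0^\infty r^{p-3}\min(1,h(r))\,dr.
\end{equation}
When $u\equiv1$, we have $q(s)=\mathbf 1\{s>c\}$, and \eqref{eq:key} and \eqref{eq:hardy} are equalities. By \eqref{eq:polar}, $A$ times the right side of \eqref{eq:hardy} is therefore $\PP(\chi^2_p>t)$. This proves \eqref{eq:sd}.

Finally, suppose that $u<1$ on a subset of positive measure of the sphere of radius $c$. Then $G(c)<1=h(c)$. For $r$ slightly larger than $c$, we get $G(r)\le G(c)<h(r)=\min(1,h(r))$. So \eqref{eq:hardy} is strict. \qed

\section{Proofs in Section~\ref{sec:volume}}

\subsection{The slices of the region}

Fix $x$, and write
\[
\rho=\|x\|,\qquad R=b+\rho^2,\qquad\delta=a/R,\qquad\vartheta=\rho^2/R\in[0,1].
\]
The case $R=0$ is trivial, so we assume $R>0$. Let $e$ be a unit vector with $x=\rho e$. For a point $\theta$, put
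\[
y=\langle\theta-x,e\rangle,\qquad z_\theta=(b+\|\theta\|^2)/R.
\]
Then $R(z_\theta-1)=2\rho y+\|\theta-x\|^2$, and hence
\[
\lambda(\theta,x)=R(z_\theta-1)+a\log z_\theta-2\rho y.
\]
For $y\in\RR$, let $z(y)$ be the unique positive root of
\begin{equation}\label{eq:z}
R(z-1)+a\log z=t+2\rho y.
\end{equation}
This root is a smooth, nondecreasing function of $y$. A point belongs to $\cC_{a,b}(x)$ if and only if $z_\theta\le z(y)$, that is, if and only if $\|\theta-x\|^2\le t-a\log z(y)$. So the slice at $y$ is a ball of squared radius
\[
Q(y)=t-a\log z(y)-y^2,
\]
and it is empty if $Q(y)<0$. If $Q(y)\ge0$, then $z_\theta=z(y)$ on the boundary of the slice. Consequently,
\begin{equation}\label{eq:slices}
\vol\cC_{a,b}(x)=\omega_{p-1}\int Q(y)_+^{(p-1)/2}\,dy.
\end{equation}
Every point of $\cC_{a,b}(x)$ has $z_\theta<1$ or $\|\theta-x\|\le c$, and so it satisfies $\|\theta\|\le\rho+c$. Also, $Q(0)=R(z(0)-1)>0$. Thus $Q$ has a positive maximum, attained at a critical point.

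\begin{lemma}[Radius and curvature]\label{lem:slices}
Let $B=\delta/(z+\delta)$, where $z=z(y)$. Then
\begin{equation}\label{eq:derivs}
Q'=-2(y+\rho B),\qquad Q''=-2+\frac{4\vartheta\delta z}{(z+\delta)^3}\le-2\Big(1-\frac{2\delta}{z^2}\Big).
\end{equation}
At every critical point of $Q$,
\begin{equation}\label{eq:crit}
Q=(1-B)\Big[t+a\Big(1-\log z-\frac{1-\vartheta B}{z}\Big)\Big].
\end{equation}
If $a\le t$ and $L_0=a/(R+2t)$, then at every critical point
\begin{equation}\label{eq:Qmax}
Q\le e^{-L_0}(t+aL_0)\le t\,e^{-2\gamma L_0/p}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:z} gives $z'=2\rho z/(Rz+a)$, from which \eqref{eq:derivs} follows.

At a critical point we have $y=-\rho B$, so \eqref{eq:z} reads $t-a\log z=R(z-1)+2\rho^2B$. Therefore
\[
Q=t-a\log z-\rho^2B^2=(1-B)(t-a\log z)+BR(z-1)+\rho^2B^2.
\]
Substituting $B=(1-B)a/(Rz)$ once in each of the last two terms gives \eqref{eq:crit}.

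For fixed $B$, the maximum over $z>0$ of $1-\log z-(1-\vartheta B)/z$ is $-\log(1-\vartheta B)$. This is at most $L:=-\log(1-B)$. Hence $Q\le e^{-L}(t+aL)$.

Since $y\le0$, equation \eqref{eq:z} gives $Rz\le R+t$. If $a\le t$, it follows that $L\ge B=a/(Rz+a)\ge L_0$. In that case $L\mapsto e^{-L}(t+aL)$ is nonincreasing on $[0,\infty)$, which gives the first inequality in \eqref{eq:Qmax}. The second follows from $1+s\le e^s$ and \eqref{eq:gamma}.
\end{proof}

\begin{lemma}[Enclosing ellipsoid]\label{lem:ellipsoid}
Let $a\le t$. Let $J$ be an interval that contains a critical point of $Q$, and suppose that $z(y)\ge z_0$ on $J$, where $z_0^2>2\delta$. Then the part of $\cC_{a,b}(x)$ with $y\in J$ has volume at most
\[
V_0\exp\Big(-\gamma L_0+\frac{\delta}{z_0^2-2\delta}\Big).
\]
\end{lemma}

\begin{proof}
Let $y^*\in J$ be critical, and put $\kappa=2\delta/z_0^2<1$. By \eqref{eq:derivs},
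\[
Q(y)\le Q(y^*)-(1-\kappa)(y-y^*)^2\qquad\text{on }J.
\]
So the part in question lies in an ellipsoid of volume $\omega_pQ(y^*)_+^{p/2}(1-\kappa)^{-1/2}$. Now use \eqref{eq:Qmax} and $-\log(1-\kappa)\le\kappa/(1-\kappa)$.
\end{proof}

We also need to know how small $z_\theta$ can be. Apply the triangle inequality to the vectors $(\theta,\sqrt b)$ and $(x,\sqrt b)$ in $\RR^{p+1}$. If $a\le t$, then every $\theta\in\cC_{a,b}(x)$ with $0<z_\theta<1$ satisfies
\begin{equation}\label{eq:range}
R(1-\sqrt{z_\theta})^2\le\|\theta-x\|^2\le t\big(1+\log(1/z_\theta)\big).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:vol}}\label{app:vol}

\paragraph{Part (i).}
Since $\gamma>1$, we have $a<t$. Put $\eta=\sqrt{t/b}$. The assumption on $b$ says that $1-4\eta\ge1/\gamma$. As $R\ge b$, we also have
\[
\delta\le\eta^2,\qquad L_0\ge\frac{\delta}{1+2\eta^2}.
\]
The right side of \eqref{eq:range} is at most $t/z_\theta$, and $Rz_\theta\ge b$. Hence $\sqrt{z_\theta}\ge1-\eta$ throughout $\cC_{a,b}(x)$.

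Let $J$ be the convex hull of $\{Q\ge0\}$. It contains the maximizer of $Q$. Since $z(y)$ is monotone, $z(y)\ge(1-\eta)^2$ on $J$. Moreover,
\[
(1-\eta)^4-2\eta^2=(1+2\eta^2)(1-4\eta)+2\eta^2+4\eta^3+\eta^4>\frac{1+2\eta^2}{\gamma}.
\]
So Lemma~\ref{lem:ellipsoid} applies with $z_0=(1-\eta)^2$, and
\[
\frac{\delta}{z_0^2-2\delta}<\frac{\gamma\delta}{1+2\eta^2}\le\gamma L_0.
\]
Therefore $\vol\cC_{a,b}(x)<V_0$.

\paragraph{Part (ii).}
Fix $p,a,b,t$ and let $R\to\infty$. Uniformly in $|y|\le2c$, equation \eqref{eq:z} gives $z=1+O(R^{-1/2})$. By \eqref{eq:derivs},
\[
Q'=-2y+O(R^{-1/2}),\qquad Q''=-2(1-2\delta)+O(R^{-3/2}).
\]
So there is a critical point $y^*=-\rho B=O(R^{-1/2})$. At this point $z=1+O(R^{-1})$, and \eqref{eq:crit} gives $Q(y^*)=t-\delta(t-a)+O(R^{-2})$. Bounding $Q$ from below by a parabola on $|y|\le2c$ and using \eqref{eq:slices}, we obtain
\[
\vol\cC_{a,b}(x)\ge V_0\big(1+(1-\gamma)\delta+O(R^{-3/2})\big).
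\]
If $\gamma<1$, this exceeds $V_0$ for large $R$. \qed

\subsection{Proof of Proposition~\ref{prop:high}}\label{app:high}

The assumptions give $1/6\le a/t\le1$ and $\gamma\ge(t-p+2)/4\ge26$.

\paragraph{Part (i).}
If $R\le Kt$, then $L_0\ge\ell:=1/(6K+12)$. Define $\beta_K>0$ by $e^{-2\beta_K}=e^{-\ell}(1+\ell)$. By \eqref{eq:Qmax}, $\max Q\le te^{-2\beta_K}$. The set $\{Q\ge0\}$ has length at most $2(\rho+c)\le2(1+\sqrt K)c$. Also,
\[
\frac{\omega_p}{\omega_{p-1}}=\int_{-1}^1(1-s^2)^{(p-1)/2}\,ds\ge p^{-1/2},
\]
because the integrand is at least $1/2$ for $|s|\le p^{-1/2}$. The claim now follows from \eqref{eq:slices}.

\paragraph{Part (ii).}
Choose $p_0$ so that the bound in (i) with $K=100$ is less than $V_0$ for all $p\ge p_0$. It remains to treat $N:=R/t>100$. In this case,
\[
\frac1{6N}\le\delta\le\frac1{100},\qquad L_0\ge\frac{\delta}{1.02}.
\]

Let $J=\{y:z(y)\ge1/4\}$. We first check that $J$ contains a critical point. If $\rho=0$, then $J=\RR$ and $y=0$ is critical. If $\rho>0$, then $J=[y_0,\infty)$, and \eqref{eq:z} gives $-y_0\ge3R/(8\rho)$. At $y_0$ we have $\rho B\le4\delta\rho\le0.04R/\rho$. Hence $Q'(y_0)>0>Q'(0)$, as required.

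By Lemma~\ref{lem:ellipsoid} with $z_0=1/4$, the slices with $y\in J$ have total volume at most
\[
V_0\exp\Big(-\frac{26\delta}{1.02}+\frac{16\delta}{0.68}\Big)\le V_0e^{-\delta}\le V_0\Big(1-\frac\delta2\Big).
\]
Every other point of $\cC_{a,b}(x)$ has $z_\theta<1/4$. By \eqref{eq:range}, such a point satisfies $z_\theta\le e^{1-N/4}$, and so $\|\theta\|^2\le tNe^{1-N/4}$. For $N>100$, we have $Ne^{1-N/4}<1/(12N)\le\delta/2$. These points therefore occupy a volume less than $V_0(\delta/2)^{p/2}\le V_0\delta/2$. Adding the two bounds finishes the proof. \qed

\section{Proofs in Section~\ref{sec:faith}}\label{app:adm}

\subsection{Proof of Lemma~\ref{lem:adm}}

Write $a=p-2$, $\pi=\pi_{a,b}$ and $\cC=\cC_{a,b}$. With $\phi$ and $k$ as in Example~\ref{ex:bayes}, put
\[
f(x,\theta)=\phi(x-\theta)\pi(\theta),\qquad g(x)=k\pi(x).
\]
Then $\cC(x)=\{\theta:f\ge g\}$ and $\log(f/g)=(t-\lambda)/2$. Superharmonicity gives $\int f\,d\theta\le\pi(x)$, so $\vol\cC(x)\le1/k$.

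Suppose that $\psi$ satisfies \eqref{eq:adm}, and let $D=\mathbf 1\{f\ge g\}-\psi$. Let $\sigma=1$ on $\{f\ge g\}$ and $\sigma=-1$ elsewhere, so that $D=\sigma|D|$.

\paragraph{Step 1: integrable weights.}
For $\varepsilon\in(0,1)$, let $N=e^{1/\varepsilon^2}$ and
\[
w(\theta)=(1+\|\theta\|^2)^{-\varepsilon}(1+\|\theta\|^2/N)^{-2}.
\]
Then $0<w\le1$ and $\int\pi w<\infty$, and $w\to1$ pointwise as $\varepsilon\to0$. The two conditions in \eqref{eq:adm} give
\[
\iint g(x)w(x)D\,d\theta\,dx\ge0,\qquad\iint f(x,\theta)w(\theta)D\,dx\,d\theta\le0.
\]
Both integrals converge absolutely; for the first, note that $\int|D|\,d\theta\le2/k$. Define
\[
H=\sigma\big(f(x,\theta)w(\theta)-g(x)w(x)\big).
\]
Subtracting the two inequalities gives $\iint H|D|\le0$, and hence
\begin{equation}\label{eq:blyth}
\iint H_+|D|\le\iint H_-.
\end{equation}
As $\varepsilon\to0$, we have $H\to|f-g|$ almost everywhere. We show next that $\iint H_-\to0$.

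\paragraph{Step 2: the integrable region.}
Write $r=\|x\|$ and $d=\|\theta-x\|$. Let $\mathcal A=\{r\ge r_0,\ d\le r/2\}$, where $r_0\ge\max(1,4c)$ is chosen in Step 3 and does not depend on $\varepsilon$.

We always have $H_-\le f$. Indeed, $H_-\le g\le f$ when $\sigma=1$, and $H_-\le fw\le f$ when $\sigma=-1$. The function $f$ is integrable outside $\mathcal A$. On $\{r<r_0\}$, this follows from $\int f\,d\theta\le\pi(x)$ and the local integrability of $\pi$. On $\{d>r/2\}$, we have $d>\|\theta\|/3$, and
\[
\int\pi(\theta)\,\PP\big(\chi^2_p>\|\theta\|^2/9\big)\,d\theta<\infty.
\]
By dominated convergence, the integral of $H_-$ outside $\mathcal A$ tends to zero.

\paragraph{Step 3: the remaining region.}
On $\mathcal A$, the segment from $x$ to $\theta$ stays at a distance between $r/2$ and $3r/2$ from the origin. Hence $\zeta=\log(w(\theta)/w(x))$ satisfies $|\zeta|\le d\,\Gamma(r)$, where
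\[
\Gamma(r)=\frac{4\varepsilon}r+\frac{24r}{N+r^2}\le\frac{28}r.
\]
In the same way, along each ray from $x$,
\[
|\lambda-d^2|\le\frac{4ad}r,\qquad|\partial_d\lambda-2d|\le\frac{4a}r.
\]

If $H_->0$, then $0$ lies between $\log(f/g)$ and $\log(f/g)+\zeta$. Both numbers are then at most $|\zeta|$ in absolute value. In particular, $|d^2-t|\le(4a+56)d/r$. Choose $r_0$, depending only on $p$ and $t$, so that this inequality forces $d\in[c/2,2c]$, and so that $\partial_d\lambda\ge c/2$ on that range.

It follows that $H_->0$ implies $|\lambda-t|\le4c\,\Gamma(r)$. On each ray, this confines $d$ to a subset of $[c/2,2c]$ of length at most $16\,\Gamma(r)$. On that subset,
\[
H_-\le g(x)w(x)\,\big|e^{\log(f/g)+\zeta}-1\big|\le C\,\pi(x)w(x)\Gamma(r).
\]
Here and below, $C$ denotes constants depending only on $p$ and $t$. Integrating first in $\theta$, and using $\pi(x)\le r^{2-p}$, we obtain
\begin{align*}
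\iint_{\mathcal A}H_-&\le C\int_{r\ge r_0}\pi(x)w(x)\Gamma(r)^2\,dx\\
&\le C\int_1^\infty r^{1-2\varepsilon}\Big(1+\frac{r^2}N\Big)^{-2}\Big(\frac{\varepsilon^2}{r^2}+\frac{r^2}{(N+r^2)^2}\Big)\,dr
\le C\big(\varepsilon+N^{-\varepsilon}\big).
\end{align*}
The last step uses the substitution $r=\sqrt N\,s$ in the second term. Since $N^{-\varepsilon}=e^{-1/\varepsilon}$, this bound tends to zero.

\paragraph{Step 4: conclusion.}
Fatou's lemma applied to \eqref{eq:blyth} gives $\iint|f-g|\,|D|=0$. The set $\{f=g\}$ is null, because for $x\ne0$ it meets each slice orthogonal to $x$ in at most a sphere. Hence $D=0$ almost everywhere. \qed

\end{document}
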